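\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\sig}{\sigma}
\newcommand{\wt}{\widetilde}
\newcommand{\sm}{\setminus}
\newcommand{\Hr}{H^1_{\rm rel}}
\DeclareMathOperator{\SL}{SL}
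\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rel}{Rel}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\para}[1]{\medskip\noindent{\bf #1}}

\title{Horocycle-invariant measures and real Rel translates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the ergodic probability measures for the horocycle flow on a stratum of holomorphic $1$-forms under which almost every surface has no horizontal saddle connection. Each is obtained from the natural measure on an $\SL(2,\R)$-orbit closure by translating the real parts of the periods by a normal vector with bounded monodromy. No hypothesis is placed on the stratum or on the orbit closure. When the Forni subspace of the orbit closure vanishes, as it always does in genus $2$, the translation is a real Rel flow. We deduce that the real Rel translates of every orbit closure equidistribute.
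\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper is about the horocycle flow on spaces of holomorphic $1$-forms and its relation to real Rel flows. Let $\cH$ be a component of the area-$1$ locus of a stratum $\Omega\cM_g(\kappa)$. We pass to a finite cover on which the zeros are labelled and which is a manifold. Every ergodic measure lifts to such a cover. The group $G=\SL(2,\R)$ acts on $\cH$, and we write
\[
g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad
u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad U=\{u_s\},\qquad P=\{g_tu_s\}.
\]
Let $\Hr$ and $H^1$ be the flat bundles with fibers $H^1(X,Z(\om);\R)$ and $H^1(X;\R)$ over $(X,\om)$, and let $p:\Hr\to H^1$ be the projection. For $z\in\ker p$, the {\em real Rel} map $\Rel_z$ adds $z$ to the class of ${\rm Re}\,\om$. It commutes with the horocycle flow $U$.

By \cite{EM}, every ergodic $P$-invariant probability measure on $\cH$ is the natural measure $m_\cN$ on an affine invariant manifold $\cN$. One would like an analogue of Ratner's measure classification \cite{Rat} for the subgroup $U$. New measures appear, since $\Rel_z m_\cN$ is $U$-invariant for all $z$. Moreover, closures of horocycles can have non-integer Hausdorff dimension \cite{CSW}, so it is not evident that a classification should exist.

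\para{Main results.} Call a $U$-invariant probability measure {\em saddle connection free} if almost every surface has no horizontal saddle connection. An ergodic measure $\nu$ has this property exactly when $g_{-t}\nu$ does not escape to infinity as $t\to\infty$.

In the period coordinates $({\rm Re}\,\om,{\rm Im}\,\om)$, an affine invariant manifold $\cN$ is the area-$1$ locus of $T\times T$ for a flat subbundle $T\subset\Hr$ over $\cN$. A normal vector $w\in\Hr/T$ is {\em bounded} if its orbit under the monodromy of $\cN$ is bounded. The closure of this orbit is then an orbit of a compact group. The {\em translate} $m_{\cN,w}$ is the measure obtained by moving $m_\cN$ from $T\times T$ to $(w'+T)\times T$ and averaging over $w'$ in this closure. The precise definition is in Section \ref{sec:limit}. If $w\in\ker p$, then $m_{\cN,w}=\Rel_w m_\cN$.

\begin{thm}\label{thm:main}
The ergodic saddle connection free $U$-invariant probability measures on $\cH$ are exactly the translates $m_{\cN,w}$, where $\cN$ is an affine invariant manifold and $w$ is a bounded normal vector.
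\end{thm}

Thus these measures are smooth, and they form countably many finite-dimensional families. The absolute part of a bounded normal vector lies in the Forni subspace of $\cN$. When this subspace vanishes, only real Rel remains.

\begin{cor}\label{cor:rel}
Let $\nu$ be an ergodic saddle connection free $U$-invariant probability measure. If $g=2$, or if $\nu$ is supported on an affine invariant manifold of rank $1$, then $\nu=\Rel_z m_\cN$ for some $\cN$ and some $z\in\ker p$.
\end{cor}

In general, $w$ need not have a bounded lift to $\Hr$, and then the translation is not given by a flat family of vectors in $\Hr$. For an example, let $\cN$ consist of covers of surfaces in the orbit of the Eierlegende Wollmilchsau, branched over the zeros and over one moving point, and let $w$ come from the Forni subspace of the base. Carrying the moving point around a loop changes every lift of $w$ by a Rel vector tangent to $\cN$. Our argument is arranged so that it never needs a splitting of $\Hr\to\Hr/T$.

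Winsor \cite{Win} proved that real Rel flows have dense orbits. He found tori that are invariant under both real Rel and $U$, and pushed them by $g_t$ along a sequence of times supplied by \cite{For21}. Our second result shows that no choice of times is needed, and it describes how a real Rel flow moves an arbitrary orbit closure.

\begin{thm}\label{thm:equi}
Let $\tau$ be any ergodic $U$-invariant probability measure on $\cH$, and let $\cM$ be the $G$-orbit closure of $\tau$-almost every point. Then $g_t\tau\to m_\cM$ as $t\to\infty$. In particular, for every affine invariant manifold $\cN$ and every $z\in\ker p$,
\[
\lim_{s\to\infty}\Rel_{sz}m_\cN=m_\cM ,
\]
where $\cM$ is the smallest affine invariant manifold that contains $\cN$ and is invariant under $\Rel_{\R z}$.
\end{thm}

We do not classify the measures carried by surfaces with horizontal saddle connections.

\para{Dimension and real Rel.} Let $\nu$ be ergodic and saddle connection free. Section \ref{sec:limit} shows that the backward geodesic of a typical surface converges exponentially fast to an affine invariant manifold $\cN$ and avoids all smaller ones. Let $R=T\cap\ker p$. A typical surface can then be projected to $\cN$, but only up to real Rel along $R$. The main step is to prove that $\nu$ is invariant under $R$, after an exponentially decaying part of the displacement has been removed. The ambiguity then does no harm, and $\nu$ can be transferred to the normal bundle of $\cN$. Invariant measures there are described in Section \ref{sec:cocycle}.

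When $\cN$ has rank at least $2$, we study the dimension of $g_{-t}\nu$ transverse to $G$-orbits. The ambiguity in the projection has size roughly $e^{-t}$, so we follow two scales, one for absolute periods and a coarser one for Rel. An arithmetic argument gives positive dimension (Section \ref{sec:positive}), and an extremal argument gives full dimension (Section \ref{sec:full}). Section \ref{sec:rel} deduces Rel invariance, and treats rank $1$ by a counting argument. The proofs are completed in Section \ref{sec:proof}.

\para{Notes and references.} Horocycle-invariant measures have been classified on loci of covers of Veech surfaces \cite{EMWM} and on eigenform loci in genus $2$ \cite{CW}, \cite{BSW}. The saddle connection free case was settled in \cite{CWY} for manifolds of rank $1$ with one-dimensional Rel and for related spaces with marked points. These papers contain the corresponding cases of Theorem \ref{thm:equi}. Measures invariant under the whole horospherical foliation are classified in \cite{LM} and \cite{SSWY}. Invariant measures arising from directions other than Rel were found in \cite{Cla}. Theorem \ref{thm:equi} was known outside a set of times of density zero \cite{For21}, and twist tori are studied further in \cite{CK}. For the ergodic theory of real Rel flows see \cite{ChW}, and for closures of absolute period leaves see \cite{CDF} and \cite{Win2}.

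The scheme of passing from positive dimension to large dimension and then applying a spectral gap comes from \cite{BFLM}, \cite{LMW} and \cite{BH}. Our use of submodularity for random boxes is modelled on \cite{BH}, and the iteration in Lemma \ref{lem:polar} is borrowed from Ar\i kan's polarization \cite{Ari}. Versions of the first and last steps of the scheme for strata are in \cite{Rac} and \cite{San}. The height function in Section \ref{sec:positive} follows ideas of Eskin--Margulis and Benoist--Quint, and the shearing argument in Section \ref{sec:rel} is Ratner's.

\section{Background}\label{sec:background}

We collect the results that we use. The letters $c,C$ denote positive constants that may change from line to line. We write $\nu_t=g_t\nu$. Integrals $\int dr$ are over $[-1/2,1/2]$, and $A_t\varphi(x)=\int\varphi(g_tu_rx)\,dr$.

\para{Period coordinates.} A tangent vector is a pair $v=(v_1,v_2)\in\R^2\otimes\Hr$, with {\em horizontal} part $v_1$ and {\em vertical} part $v_2$. We write $x+v$ for the endpoint of the segment in period coordinates, and identify $w\in\Hr$ with $(w,0)$. If $x$ has no horizontal saddle connection and $z\in\ker p$, then $\Rel_z$ is defined and continuous near $x$ \cite{BSW}.

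On $\Hr$ we use the norm $\|w\|_x=\sup_\gamma|w(\gamma)|/|\int_\gamma\om|$, where $\gamma$ runs over saddle connections. By \cite[\S2]{AGY} and \cite[\S5]{AG}, if $\|v\|_x$ is less than an absolute constant, then $x+v$ is defined and the norms at $x$ and $x+v$ differ by a factor of at most $2$. Under parallel transport,
\begin{equation}\label{eq:norm}
\|w\|_{gx}\le\|g\|\,\|w\|_x .
\end{equation}
So under $g_t$ the horizontal part of a tangent vector does not shrink and the vertical part does not grow. If $v$ is small at $x$ and $g_tv$ is small at $g_tx$, it is therefore small in between, and $g_t(x+v)=g_tx+g_tv$. On $H^1$ and its tensor constructions we use the Hodge norm, which also satisfies (\ref{eq:norm}) on $H^1$.

\para{Affine invariant manifolds.} An affine invariant manifold $\cN$ is properly immersed. Its local branches are called {\em sheets}, and a point of $\cN$ always comes with a sheet. A {\em special} subset of $\cN$ is a closed $G$-invariant proper subset, possibly empty. The self-intersection locus is special.

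\begin{thm}[\cite{EM}, \cite{EMM}]\label{thm:EMM}
There are countably many affine invariant manifolds, every closed $G$-invariant set is a finite union of them, and every ergodic $P$-invariant probability measure is one of the $m_\cN$. Given $\varphi\in C_c(\cH)$ and $\eps>0$, there is a special $\cN'\subset\cN$ such that, uniformly on compact subsets of $\cN\sm\cN'$, we have $|L^{-1}\int_0^LA_t\varphi\,dt-m_\cN(\varphi)|<\eps$ for large $L$.
\end{thm}

\begin{thm}[\cite{EMM}, Proposition 2.13]\label{thm:f}
For every special $\cN\subset\cH$ there are $\kappa>0$ and a function $f=f_\cN:\cH\to[1,\infty]$ with compact sublevel sets, infinite exactly on $\cN$, such that
\[
f(gx)\le C\|g\|^Cf(x),\qquad A_tf\le Ce^{-\kappa t}f+C\quad(t\ge0).
\]
\end{thm}

Here we have iterated the inequality of \cite{EMM}, replaced circles by horocycle arcs, and passed to the lower semicontinuous envelope. We also use two features of the construction in \cite{EMM}. The function $f_\emptyset$ lies between constant multiples of two negative powers of the length of the shortest saddle connection, and we may assume $f_\cN\ge f_\emptyset$. On a compact subset of $\cH$, the function $f_\cN$ lies between constant multiples of two negative powers of the distance to $\cN$.

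Any $x$ can be moved into a fixed compact set by some $g$ with $\|g\|\le Cf_\emptyset(x)^C$. Hence the Hodge norm on $H^1$ and the quotient of the norm on $\Hr$ agree up to a factor $Cf_\emptyset^C$, and nonzero integral tensors of a given type have norm at least $cf_\emptyset^{-C}$.

By \cite{AG}, the representation of $G$ on $L^2(m_\cN)$ has a spectral gap. So $g_t$ and $U$ act ergodically, and for $\varphi\in C_c^\infty(\cH)$,
\begin{equation}\label{eq:gap}
\|A_t\varphi-m_\cN(\varphi)\|_{L^2(m_\cN)}\le Ce^{-ct}.
\end{equation}

\para{Algebraic hulls.} Fix $\cN$, with real tangent bundle $T$ and $R=T\cap\ker p$. The {\em rank} of $\cN$ is half the dimension of $p(T)$. For $y\in\cN$, let $\Pi_y\subset H^1$ be the span of ${\rm Re}\,\om$ and ${\rm Im}\,\om$. Let $H^a_y$ be its symplectic complement in $p(T)$, and let $H_y=T\cap p^{-1}(H^a_y)$. An {\em invariant subbundle} is measurable and $G$-invariant. Lyapunov exponents are taken with respect to $g_t$ and $m_\cN$.

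\begin{thm}\label{thm:hull}
The following hold over $\cN$.
\begin{enumerate}
\item (\cite{AEM}, \cite[Appendix A]{EM}, \cite{For02}) There is a flat symplectic decomposition $H^1=p(T)\oplus F\oplus E$. The {\em Forni subspace} $F$ has bounded monodromy. Every nonzero invariant subbundle of $E$ has top exponent in $(0,1)$ and is not isotropic.
\item (\cite{Wri}, \cite{Fil16}, \cite{Fil17}, \cite{For02}) The Galois conjugates $W^\iota$ of $p(T)$ are real, and their direct sum $W$ is defined over $\mathbb{Q}$. The decomposition $W=\Pi\oplus H^a\oplus\bigoplus_{\iota\ne{\rm id}}W^\iota$ respects the Hodge structure. Each nonzero summand has positive top exponent. The top exponent $\lam$ of $H^a$ is less than $1$.
\item (\cite{EFW}) The algebraic hull of a flat subbundle of $H^1$ or $\Hr$ is the stabilizer of the tautological plane in the Zariski closure of monodromy. For $T$ it is $\SL(\Pi)\times(\Sp(H^a)\ltimes\Hom(H^a,R))$. For $W$ it is the product of the symplectic groups of the summands in (2).
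\end{enumerate}
\end{thm}

The hull preserves all invariant subbundles, and fixes all invariant sections, of subquotients of tensor constructions. For the last sentence of (3), recall that monodromy is Zariski dense in each $\Sp(W^\iota)$. A pseudo-Anosov element has its largest eigenvalue on $p(T)$ alone. By Galois conjugation no two factors are linked, so the Zariski closure is the full product.

\section{The Kontsevich--Zorich cocycle along horocycles}\label{sec:cocycle}

In this section we fix $\cN$ and study cocycles over $m_\cN$. Let $\cE$ be a continuous normed bundle over $\cN$ with a linear action of $G$ such that $\|\xi\|_{gy}\le\|g\|^C\|\xi\|_y$. Let $\lam^+$ be its top exponent, and let $\lam^-$ be the smallest top exponent of a nonzero invariant subbundle. The next argument is that of \cite{BEW}.

\begin{lem}\label{lem:growth}
For every $\eps>0$ there is a special $\cN'\subset\cN$ such that, uniformly for $y$ in a compact subset of $\cN\sm\cN'$ and nonzero $\xi\in\cE_y$, we have for large $L$
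\[
\int\log\frac{\|\xi\|_{g_Lu_ry}}{\|\xi\|_y}\,dr\ge(\lam^--\eps)L,\qquad
\int\big(\log\|g_Lu_r|_{\cE_y}\|-\lam^+L\big)^+dr\le\eps L .
\]
\end{lem}

\begin{proof}
If not, Theorem \ref{thm:EMM} gives counterexamples $(y_j,\xi_j,L_j)$ with $L_j\to\infty$ such that the distribution of $g_tu_ry_j$, for $0\le t\le L_j$, tends to $m_\cN$. The second inequality holds for large $j$ by the subadditive ergodic theorem. For the first, let $\hat m$ be a limit of the corresponding distributions on the projective bundle. It is $P$-invariant, and the left side divided by $L_j$ tends to the $\hat m$-integral of the forward growth rate $\chi(y,\xi)$.

The function $\chi$ is invariant under lower triangular matrices. By the Mautner phenomenon it is $U$-invariant $\hat m$-almost everywhere. So for $\hat m$-almost every $(y,\xi)$, we have $\chi(gy,g\xi)=\chi(y,\xi)$ for almost every $g\in G$. The vectors with $\chi(gy,g\xi)<\lam^-$ for almost every $g$ form an invariant subbundle with top exponent less than $\lam^-$, which must be zero. Thus $\chi\ge\lam^-$ almost everywhere, a contradiction.
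\end{proof}

When $\lam^-=\lam^+$, it follows that any given vector grows by the factor $e^{\lam^+L+o(L)}$ for most $r$. The next lemma adapts arguments of Guivarc'h--Raugi and Gol'dsheid--Margulis.

\begin{lem}\label{lem:simple}
If $\cN$ has rank at least $2$, then the exponent $\lam$ of $H^a$ is simple.
\end{lem}

\begin{proof}
The algebraic hull $\mathbf A\subset\Sp$ of the cocycle restricted to the upper triangular group is amenable \cite{Zim}. Choose measurable symplectic frames $\phi_y$ of $H^a_y$ in which this cocycle takes values in $\mathbf A$. Let $u_q^-$ be the transpose of $u_q$, and put $\beta_y(q)=\phi_y^{-1}u^-_{-q}\phi_{u^-_qy}$. For almost every $y$, the map $\beta_y$ is approximately continuous at $0$. By Theorem \ref{thm:hull}(3), the union of the cosets $\beta_y(q)\mathbf A$ over any conull set of $q$ is Zariski dense in $\Sp$.

Let $K$ be a set of positive measure on which the frames are bounded and the approximate continuity is uniform. Let $y\in K$ be typical, let $t_j\to\infty$ be return times to $K$, and let $a_j\in\mathbf A$ be the matrix of $g_{t_j}$ at $y$. The relation $g_tu_q^-=u^-_{qe^{-2t}}g_t$ gives
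\[
a_j\beta_y(q)\in\beta_{g_{t_j}y}(qe^{-2t_j})\mathbf A .
\]
Let $\pi$ be any limit of $a_j/\|a_j\|$. Then $\pi\beta_y(q)$ lies in the Zariski closure of $\R\mathbf A$ for almost every $q$. Hence $\pi\Sp$ lies in one irreducible component of this closure. Write $\pi=a\pi'$ with $a\in\mathbf A$ and $\pi'\Sp$ in the Zariski closure of $\R\mathbf A^\circ$.

The identity component $\mathbf A^\circ$ acts by similarities on any minimal invariant subspace $\ell$. So for all $g\in\Sp$, the map $\pi'g$ preserves $\ell$ and is a multiple of an isometry there. It follows that the image of $\pi'$ lies in $\ell$. It also follows that $\dim\ell=1$, since transvections can fix one vector of $\ell$ and make the image of an independent vector arbitrarily long. Thus $\pi$ has rank one, and $\ell$ is unique, hence $\mathbf A$-invariant. It defines a line $\ell_y$ in the top Oseledets space $O_y$.

Rotation by a right angle produces a second $g_t$-invariant line $\ell^-_y$. By ergodicity and irreducibility, $\ell_y$ and $\ell^-_y$ pair nontrivially almost everywhere. Shrink $K$ so that the pairing is bounded below on $K$. Pairing with $\ell^-$ then shows that $\|a_j\|\le C\|a_j|_\ell\|$. If $d=\dim O_y>1$, we conclude that $\det(g_t|_{O_y})/\|g_t|_{\ell_y}\|^d\to0$ along returns to $K$. The logarithm of this ratio is an additive cocycle of mean zero, so this contradicts Atkinson's recurrence theorem \cite{Atk}.
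\end{proof}

\para{Measures on the normal bundle.} Let $\wt F=p^{-1}(F)$, and let $\cX$ be the total space of $\wt F/R$ over $\cN$. Every bounded normal vector $w$ lies in $\wt F/R$. Let $\eta_w$ be the measure on $\cX$ that is locally the product of $m_\cN$ with Haar measure on the closure of the monodromy orbit of $w$.

We will use the following construction. To a probability measure $\eta$ on a vector space, associate the John ellipsoid of the polar of $\{\xi^*:\int\min(|\xi^*|,1)\,d\eta\le\eps\}$. This gives a positive semidefinite symmetric $2$-tensor that depends equivariantly on $\eta$. It is nonzero for small $\eps$ unless $\eta$ is the point mass at $0$.

\begin{lem}\label{lem:noE}
A $U$-invariant probability measure on $E$ that projects to $m_\cN$ is supported on the zero section.
\end{lem}

\begin{proof}
Otherwise ${\rm Sym}^2E$ has a nonzero semidefinite $U$-invariant measurable section. By ergodicity these sections form a cone in a finite-dimensional space, and $g_t$ preserves this cone. So there is such a section $s$ with $g_ts(y)=e^{kt}s(g_ty)$ for some $k\in\R$. Vectors in the range of $s$ have exponent $k/2$. This range is $P$-invariant, so its projectivization carries a $P$-invariant measure. The proof of Lemma \ref{lem:growth} and Theorem \ref{thm:hull}(1) give $0<k<2$.

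For typical $y$, the tensor $s_a=g^{-1}s(gy)$ depends only on the second row $a$ of $g$, and is homogeneous of degree $k$ in $a$. When $\det(a',a)=1$, the symplectic pairing $\langle s_a,s_{a'}\rangle$ is a value of a $g_t$-invariant function on $\cN$. So for almost all $a,a'$,
\[
\langle s_a,s_{a'}\rangle=C_1|\det(a,a')|^k
\]
with $C_1$ constant. If $C_1=0$, the ranges of the $s_a$ span an isotropic invariant subbundle, which is impossible. If $C_1\ne0$, the kernel $|q-q'|^k$ on $\R\times\R$ has finite rank. This is also impossible, since the functions $|q-q'|^k$ of $q$ are singular at different points.
\end{proof}

\begin{lem}\label{lem:flat}
A $U$-invariant probability measure $\eta$ on $\cX$ that projects to $m_\cN$ is an average of measures $\eta_w$ with $w$ bounded.
\end{lem}

\begin{proof}
Let $\hat\cN\to\cN$ be the flat principal bundle for the compact closure of the monodromy on $F$. It is $G$-ergodic by Theorem \ref{thm:hull}(3), so $U$ and $g_t$ act ergodically on it. Over $\hat\cN$, the action on $\cX$ has the form $(\xi,z)\mapsto(\xi,z+c(g,y)\xi)$ on $F\times(\ker p/R)$. Lift $\eta$ and take a $U$-ergodic component. On it $\xi$ is constant. Subtracting from $z$ its coordinatewise conditional median, we may assume that the additive cocycle $c'=c(\cdot,\cdot)\xi$ vanishes on $U$ and that $z$ is constant.

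Now $c'(g_t,\cdot)$ is $U$-invariant, so it equals $kt$ for a constant vector $k$. For the rotation $\omega_0$ by a right angle, $\omega_0g_t=g_{-t}\omega_0$ gives $c'(\omega_0,g_ty)=c'(\omega_0,y)-2kt$. Recurrence forces $k=0$, and then $c'(\omega_0,\cdot)$ is constant. So $c'$ is a homomorphism on $G$, and it vanishes. Thus $\eta$ is $G$-invariant.

The fiber measures of a $G$-ergodic component of $\eta$ are, by the above, images of Haar measure under maps that are equivariant for the compact group. Indeed, the $G$-invariant sections of $\wt F/R$ over $\hat\cN$ form a finite-dimensional representation of that group. So these measures have compact support. Their moments are $G$-invariant tensors, which are flat by Theorem \ref{thm:hull}(3). Hence each component is some $\eta_w$.
\end{proof}

\section{Limiting manifolds and translates}\label{sec:limit}

In this section we define $m_{\cN,w}$, and we attach a manifold $\cN$ to every ergodic saddle connection free measure.

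\para{Surfaces near a sheet.} Let $\cU_\delta$ be the set of surfaces $x=y+w$ with $y\in\cN$, $w\in p^{-1}(F\oplus E)$ and $\|w\|_y\le\delta$, each marked with the sheet of $y$. We carry the flat bundles of Theorem \ref{thm:hull} and the plane $\Pi_y$ from $y$ to $x$, and measure them with the Hodge norm at $x$. They do not change when $(y,w)$ is replaced by $(y-z,w+z)$ with $z\in R$, and they are $P$-equivariant.

\begin{lem}\label{lem:psi}
Let $\cE$ be a tensor bundle built from the summands in Theorem \ref{thm:hull}(1) and (2), with $\lam^->0$. There are a special $\cN'\subset\cN$, constants $\theta,s,\delta,c_0\in(0,1)$ and $t_1>0$, and an operator $\cP$ that averages over elements $g_{t_1}u_r$ with $|r|\le1$, such that
\[
\psi(x,\xi)=f_{\cN'}(x)^\theta\|\xi\|_x^{-s}\quad\text{satisfies}\quad\cP\psi\le c_0\psi\quad\text{on }\cU_\delta .
\]
\end{lem}

\begin{proof}
Take $\cN'$ from Lemma \ref{lem:growth} with $\eps=\lam^-/4$, and put $f=f_{\cN'}$. Fix a small $\epsilon>0$ and let $\cP=A_{\epsilon t}A_{(1-\epsilon)t}$. We claim that $\cP$ decreases $\log f-s\log\|\xi\|$ by at least $1$ when $s$ is small, then $t$ is large, and then $\delta$ is small.

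If $f(x)\ge e^{\kappa\epsilon t}$, then $\log f$ drops on average by at least $\kappa\epsilon t-C$, while $\log\|\xi\|$ changes by at most $Ct$. If $f(x)<e^{\kappa\epsilon t}$, then $\log f$ increases on average by at most $C$. In this case the first step lands in a compact subset of $\cH\sm\cN'$, independent of $t$, with probability at least $1-\epsilon$. For small $\delta$ the orbit of $x$ follows that of $y$ as closely as we wish. By Lemma \ref{lem:growth}, $\log\|\xi\|$ grows on average by at least $\lam^-t/2$. This proves the claim. The increments are bounded, so $\cP$ contracts a small power of $f\|\xi\|^{-s}$.
\end{proof}

For a $U$-invariant measure, $\int\cP^k\varphi\,d\nu_t=\int\varphi\,d\nu_{t+kt_1}$. Also, by (\ref{eq:norm}) there is $\delta'>0$ such that a trajectory of $\cP$ that ends in $\cU_{\delta'}$ has stayed in $\cU_\delta$. So we may iterate inequalities that hold on $\cU_\delta$, provided we only integrate over trajectories that end in $\cU_{\delta'}$.

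\para{Tempered surfaces.} We say $x$ is {\em tempered} if $g_{-t}x$ returns to some compact set at integer times $t_j\to\infty$ with $t_{j+1}-t_j=O(\log t_j)$. A tempered surface has no horizontal saddle connection.

\begin{lem}\label{lem:lift}
Let $y\in\cN$ be tempered. Parallel transport on $\wt F$ along $g_{-t}y$, and its inverse, grow at most polynomially in $t$. A class in $H^1$ whose norm decays exponentially along $g_{-t}y$ has a unique lift to $\Hr$ with the same property.
\end{lem}

\begin{proof}
Given $\xi\in H^1$, choose a lift $w_j$ of comparable norm at time $-t_j$. Then $w_{j+1}-w_j$ lies in the trivial bundle $\ker p$, and by (\ref{eq:norm}) it has size at most $t_j^C\|\xi\|_{g_{-t_j}y}$. Now sum over $j$.
\end{proof}

If $y$ is tempered and $w\in\Hr$ grows at most polynomially along $g_{-t}y$, we define $y+w=g_t(g_{-t}y+e^{-t}w)$ for large $t$. Let $\cZ$ be the set of pairs $(y,w)$ with $y\in\cN$ tempered and $w\in\wt F_y$. The group $U\times R\times R$ acts on $\cZ$, the two copies of $R$ translating $y$ and $w$. The quotient by the second copy is a subset of $\cX$. Let $\cY$ be the quotient by the action $(y,w)\mapsto(y-z,w+z)$. It maps to $\cH$ by $(y,w)\mapsto y+w$. Pulling back to $\cZ$ with Haar measure on the fibers gives a bijection between $\sigma$-finite $U\times R$-invariant measures on $\cY$ and on the tempered part of $\cX$.

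\begin{lem}\label{lem:mass}
Corresponding measures $\nu$ on $\cY$ and $\eta$ on $\cX$ have the same total mass.
\end{lem}

\begin{proof}
Suppose $\nu$ is finite. Choose a measurable section $x\mapsto w(x)$ of $\cZ\to\cY$, and put $c(z,x)=w(\Rel_zx)-w(x)\in R$. For $|z|\le\rho$, the backward geodesics of $x$ and $\Rel_zx$ are close after time $O(\log\rho)$. By Lemma \ref{lem:lift}, $c(z,x)=o(\rho)$ for most pairs $(z,x)$ with $|z|\le\rho$.

Let $b_\rho$ be the volume of the ball of radius $\rho$ in $R$. The set of points of $\cZ$ with $|w-w(x)|\le\rho$ has measure $b_\rho\nu(\cY)$. It meets the fiber of $\cZ\to\cX$ through $(x-w(x),w(x))$ in $\{z:|z-c(z,x)|\le\rho\}$. Along a sequence $\rho\to\infty$, this set has volume at least $(1-o(1))b_\rho$ in almost every fiber. Fatou's lemma gives $\eta(\cX)\le\nu(\cY)$. The opposite inequality is symmetric.
\end{proof}

For a bounded normal vector $w$, we define $m_{\cN,w}$ to be the image in $\cH$ of the measure on $\cY$ that corresponds to $\eta_w$. It is a saddle connection free $U$-invariant probability measure. We have $g_tm_{\cN,w}=m_{\cN,e^tw}$. Over a small ball in $\cN$, a flat complement to $R$ in $\wt F$ gives a section of both quotient maps. So for small $w$ the measure has the local form described in the introduction, and $m_{\cN,w}\to m_\cN$ as $w\to0$.

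We call an ergodic $U$-invariant probability measure $\nu$ on $\cY$ {\em regular} if its image in $\cH$ satisfies $\sup_t\int f_{\cN'}\,d\nu_t<\infty$ for every special $\cN'\subset\cN$.

\begin{thm}\label{thm:limit}
Let $\mu$ be an ergodic saddle connection free $U$-invariant probability measure. There is an affine invariant manifold $\cN$ such that almost every $x$ has the form $y+w+w'$, where $(y,w)\in\cZ$, $p(w')\in E$, and $w'$ decays exponentially along $g_{-t}y$. The class of $(y,w)$ in $\cY$ and the vector $w'$ are unique and $U$-equivariant. The resulting measure $\nu$ on $\cY$ is regular.
\end{thm}

\begin{proof}
For every special $\cN'\subset\cH$, one of the following holds.
\begin{enumerate}
\item[(a)] $\sup_t\int f_{\cN'}\,d\mu_t<\infty$.
\item[(b)] For almost every $x$, we have $f_{\cN'}(g_{-t}x)>e^{\kappa t/2}$ for all large $t$.
\end{enumerate}
Indeed, suppose (b) fails at a point $x$ whose horocycle equidistributes. Then $\mu_{t_0}$ is the limit of the averages $A_{t+t_0}$ at $g_{-t}x$, and Theorem \ref{thm:f} gives (a). In case (a), the Borel--Cantelli lemma gives $f_{\cN'}(g_{-t}x)=O(t^2)$ almost surely, so the cases are exclusive.

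The measures $\mu_t$ are tight by \cite{MW}, so (a) holds for $\cN'=\emptyset$. For large $t_0$ we have $A_{t_0}f_\emptyset\le f_\emptyset/2$ outside a compact set. So the probability that a geodesic avoids a slightly larger compact set $K_0$ during a given time interval of length $k$ is at most $Ce^{-ck}$. Hence almost every $x$ is tempered, with respect to $K_0$.

Let $\cN$ be a minimal affine invariant manifold satisfying (b). If there is none, take $\cN=\cH$ and $w=w'=0$. By minimality, (a) holds for all special subsets of $\cN$, including its self-intersection locus. Sheets are linear in period coordinates. So at each large return time $t$, one sheet is within $e^{-ct}$ of $g_{-t}x$, and all others are at distance at least $t^{-C}$. The gaps are $O(\log t)$, so it is always the same sheet. The vertical part of the displacement modulo $T$ tends to $0$ and does not shrink under $g_{-t}$, so it vanishes. Thus $g_{-t}x\in\cU_{\delta'}$ for large $t$. The sheet is unique, and hence $U$-equivariant.

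Let $\xi$ be the component of ${\rm Re}\,\om$ in $E$. It is constant along horocycles. Apply Lemma \ref{lem:psi} to $E$. For fixed $t_0$, the $\mu_{t_0}$-measure of the set of $x\in\cU_{\delta'}$ with $\|\xi\|_{g_{-t}x}>e^{-ct}\|\xi\|_x$ is at most $Ce^{-ct}$. So $\xi$ decays exponentially almost surely. Let $w'$ be its lift from Lemma \ref{lem:lift}. The rest of the displacement lies in $\wt F$ and is unique modulo $R$. Finally, the backward geodesics of $x$ and $y+w$ converge exponentially fast, so (b) fails for $\nu$ and every special subset of $\cN$.
\end{proof}

The same uniqueness shows that $\cY\to\cH$ is injective almost everywhere for any regular measure $\nu$. We identify $\nu$ with its image.

\begin{lem}\label{lem:seq}
If $\nu$ is regular, then $\nu_{-t}\to m_\cN$ along some sequence $t\to\infty$.
\end{lem}

\begin{proof}
We argue as in \cite{For21}. Every limit of Ces\`aro averages of $\nu_{-t}$ is a $P$-invariant probability measure on $\cN$ giving no mass to special subsets, so it is $m_\cN$. Let $\varphi_S$ be the average of $\varphi\in C_c(\cH)$ along horocycle arcs of length $S$. Then $|\nu_{-t}(\varphi)-m_\cN(\varphi)|\le\nu_{-t}(|\varphi_S-m_\cN(\varphi)|)$. The Ces\`aro limit of the right side tends to $0$ as $S\to\infty$.
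\end{proof}

\para{Charts.} For $y_0\in\cN$, let $V=V_{y_0}=\R^2\otimes H_{y_0}$. Split $V=V^a\times V^R$ orthogonally, where $V^R=\R^2\otimes R$ and $V^a\cong\R^2\otimes H^a_{y_0}$. Let $D_a$ and $D_R$ be the dimensions of $V^a$ and $V^R$. For small $v=(v^a,v^R)\in V$, let $y(v)$ be $y_0+v$ rescaled to area $1$. A {\em chart} is a small set of surfaces
\[
x=hy(v)+w,
\]
where $h\in G$ is near the identity, and $w$ is small and lies in a fixed flat complement to $R$ in $\wt F$. We always assume that a chart extends to one ten times as large. We use the coordinates
\[
r=h_{12}/h_{11},\qquad q=h_{21}/h_{22},\qquad d=h_{22}.
\]
If $\Delta$ denotes the difference of coordinates, then
\begin{equation}\label{eq:hh}
h'h^{-1}=\begin{pmatrix}1+O(|\Delta d|+|\Delta q|)&O(\Delta r)\\O(\Delta q)&1+O(|\Delta d|+|\Delta q|)\end{pmatrix}.
\end{equation}
The horocycle flow fixes $v,w,q,d$, and moves $r$ at speed close to $1$.

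Fix a regular measure $\nu$ until the end of Section \ref{sec:rel}. Given a chart, let $\sig_t$ be the image on $V$ of the restriction of $\nu_t$ to the chart. For every $\eps>0$, the middle halves of finitely many charts carry all but $\eps$ of $\nu_t$ for all sufficiently negative $t$. We say a set is {\em uniform} if it is compact and the estimates in the definition of tempered and in Lemma \ref{lem:lift} hold uniformly on it, with $w$ bounded. There are uniform sets of measure arbitrarily close to $1$.

\section{Positive dimension}\label{sec:positive}

In this section and the next, $\cN$ has rank at least $2$.

\begin{thm}\label{thm:positive}
There is $c_1>0$ with the following property. In any chart, the $\sig_t$-measure of the preimage of a union of $e^{c_1n}$ cubes of side $e^{-n}$ in $V^a$ tends to $0$, uniformly as $n\to\infty$ and $t\to-\infty$.
\end{thm}

Concentration would produce integral matrices that nearly preserve the tautological plane. We show that such matrices are rare. Let $\cA=\bigoplus_\iota\End(W^\iota)$, which is defined over $\mathbb{Q}$. For $\xi\in\Lambda^j\cA$, write $\xi=\xi_0+\xi_1$, where $\xi_0$ is fixed by the hull of $W$ and $\xi_1$ lies in the sum of its nontrivial irreducible representations. By Theorem \ref{thm:hull}, the bundle of vectors $\xi_1$ has $\lam^->0$. We take $f=f_{\cN'}$, $\psi$ and $\cP$ from Lemma \ref{lem:psi} for this bundle. At $x=y+w$, let $|\xi_0|$ be the Hodge norm of $\xi_0$ at $y$. Two unitary frames adapted to the decomposition of $W$ differ by an element of the hull. So $|\xi_0|$ is $P$-invariant and does not depend on the choice of $y$. We say $\xi$ is {\em essential} if it is integral and is not fixed by $\Sp(p(T))$.

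\begin{lem}\label{lem:dioph}
For $M\ge1$ and $\rho\le1$, the set of $x\in\cU_{\delta'}$ that have an essential $\xi$ with $|\xi_0|\le M$ and $\|\xi_1\|_x\le\rho$ has $\nu_t$-measure at most $CM\rho^c$.
\end{lem}

\begin{proof}
Let $\cN_M$ be the set of $y\in\cN$ that have an essential $\xi$ with $|\xi_0|\le M$ and $\xi_1=0$. It is closed and invariant. It has measure zero, because a tensor fixed by $\SL(\Pi)$ for a positive measure set of planes $\Pi$ is fixed by $\Sp(p(T))$. So $\cN_M$ is special.

Let $\Phi(x)$ be the sum of $\psi(x,\xi_1)$ over essential $\xi$ with $|\xi_0|\le M$ and $\|\xi_1\|_x\le1$. A term of $\cP\Phi(x)$ that does not come from a term of $\Phi(x)$ has $1<\|\xi_1\|_x\le C$. By Section \ref{sec:background}, there are at most $C(Mf(x))^C$ such terms. Hence $\cP\Phi\le c_0\Phi+C(Mf)^k$ on $\cU_\delta$ for some $k\ge1$, and so
\[
\cP(\Phi^{1/k})\le c_0^{1/k}\Phi^{1/k}+CMf .
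\]
Iterate this from time $t-lt_1$ to time $t$, and let $l\to\infty$. The function $\Phi$ is bounded near compact subsets of $\cN\sm(\cN'\cup\cN_M)$. By regularity the initial term tends to $0$ in probability, and the integrals of $f$ are bounded. After truncating $\Phi$ and removing the truncation, we get $\int_{\cU_{\delta'}}\Phi^{1/k}\,d\nu_t\le CM$. Now apply Markov's inequality.
\end{proof}

Let $\pi_x$ be the symplectic projection to $\Pi_x$. An {\em $(L,l)$-symmetry} at $x$ is an integral $\gamma\in\cA$ with $\|\gamma\|_x\le e^L$ and $\|(1-\pi_x)\gamma\pi_x\|_x\le e^{-l}$. Let $Y_j(L,l)$ be the set of $x\in\cU_{\delta'}$ that have $j$ linearly independent $(L,l)$-symmetries, not all scalar on $p(T)$.

\begin{lem}\label{lem:sym}
For each $j\ge1$ there is $K_j$ such that $\nu_t(Y_j(L,K_jL))\to0$ as $L\to\infty$ and $t\to-\infty$.
\end{lem}

\begin{proof}
We use downward induction on $j$. For $j>\dim\cA$ the set is empty. Suppose that $\nu_t(Y_j(L,K_jL))$ is bounded below along a sequence. Let $S=KL+O(1)$ be a multiple of $t_1$. We will choose $K'\ll K\ll K_j$, independently of the lower bound.

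Consider trajectories of $\cP$ from time $t-S$ to time $t$. We can find a starting point $x$ with $f(x)$ bounded such that:
\begin{itemize}
\item a definite proportion of the trajectories end in $Y_j(L,K_jL)$ and in a fixed compact set;
\item $x\notin Y_{j+1}(3S,3K_{j+1}S)$;
\item no essential $\xi$ has $|\xi_0|\le Ce^{jL}$ and $\|\xi_1\|_x\le e^{-K'L}$.
\end{itemize}
The last two conditions hold for most $x$, by induction and Lemma \ref{lem:dioph}.

The symmetries at the endpoints pull back to $(3S,K_jL-3S)$-symmetries at $x$. By the second condition, they all span a single $j$-dimensional rational subspace $\cA'$. Let $\xi$ be a primitive integral generator of $\Lambda^j\cA'$. We claim that $\xi$ is essential. Otherwise $\cA'$ is invariant under $\Sp(p(T))$ and is not scalar on $p(T)$, so it contains one of the two nontrivial irreducible summands of $\End(p(T))$. Each of these contains a bounded element with $\|(1-\pi_x)\gamma\pi_x\|=1$, namely $b\pm b^*$, where $b:\Pi_x\to H^a_x$ and $b^*$ is the symplectic adjoint. But by Cramer's rule, bounded elements of $\cA'$ satisfy $\|(1-\pi_x)\gamma\pi_x\|\le e^{CS-K_jL}$. This proves the claim.

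At the endpoints, $\|\xi\|\le e^{jL}$. So $|\xi_0|\le Ce^{jL}$, and the third condition gives $\|\xi_1\|_x>e^{-K'L}$. By Lemma \ref{lem:psi}, the proportion of trajectories that end in $\cU_{\delta'}$ with $\|\xi_1\|\le Ce^{jL}$ is at most $Cc_0^{S/t_1}e^{s(j+K')L}$. This tends to $0$ if $K$ is large, contradicting the first condition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:positive}]
In any set, the points that do not return under $u_k$ for any integer $1\le k\le e^{2c_1n}$ have measure at most $e^{-2c_1n}$. So outside a set of measure $e^{-c_1n}$, a point $x$ over one of the cubes returns to the chart over the same cube. Parallel transport along this return gives an integral $\gamma\in\cA$ with $\|\gamma\|\le Ck$, and $\gamma\Pi_x$ is within $Ce^{-n}$ of $\Pi_x$. The matrix $\gamma$ is not scalar on $p(T)$, since at the nearby point of $\cN$ it sends ${\rm Re}\,\om+k\,{\rm Im}\,\om$ close to ${\rm Re}\,\om$. Thus $x\in Y_1(3c_1n,(1-3c_1)n)$. For small $c_1$, Lemma \ref{lem:sym} applies.
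\end{proof}

\section{Full dimension}\label{sec:full}

Let $n$ be a large real parameter. For $a\ge b>0$, the {\em round box} $Q(a,b)\subset V$ is the product of the ball of radius $e^{-an}$ in $V^a$ and the ball of radius $e^{-bn}$ in $V^R$.

\begin{thm}\label{thm:full}
For every chart, $a\ge1$ and $\eps>0$,
\[
\lim_{n\to\infty}\sig_{-n}\big\{v:\sig_{-n}(v+Q(a,1))\ge e^{\eps n}\vol Q(a,1)\big\}=0 .
\]
\end{thm}

\para{Information.} A {\em box} is a symmetric convex body. For a measure $\sig$ on $V$ of mass at most $1$, and $v\in V$, put
\[
I(B)=-\tfrac1n\log\sig(v+B),\qquad J(B)=I(B)+\tfrac1n\log\vol B .
\]
We work along sequences $n\to\infty$, with $\sig$ depending on $n$. A statement holds {\em typically} if it holds outside a set of measure $o(1)$. We suppress errors $o(1)$ in inequalities between values of $I$ and $J$.

\begin{lem}\label{lem:info}
For boxes $B,B'$ that do not depend on $v$, the following hold typically.
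\begin{enumerate}
\item If $B'\subset B$, then $J(B')\le J(B)$.
\item If $\sig=\sig^1+\dots+\sig^k$, then $\sig(v+B)\le ke^{o(n)}\sig^i(v+B)$, where $(v,i)$ is distributed according to $\sig^i$.
\item $I(B+B')+I(B\cap B')\le I(B)+I(B')$, and likewise for $J$.
\end{enumerate}
\end{lem}

\begin{proof}
By John's theorem and simultaneous diagonalization, $B$ and $B'$ are comparable to dyadic rectangles in a common basis. Write $B[v]$ for the tile containing $v$ in the corresponding tiling. The integral of $\sig(v+CB)/\sig(B'[v])$ is at most $C'\vol B/\vol B'$. With $B=B'$, this lets us replace $v+B$ by $B[v]$. It also gives (1), and (2) is similar. For (3), summing over tiles gives
\[
\int\frac{\sig(B[v])\,\sig(B'[v])}{\sig((B\cap B')[v])\,\sig((B+B')[v])}\,d\sig\le1 .
\]
Finally, $\vol(B+B')\vol(B\cap B')$ is comparable to $\vol B\vol B'$.
\end{proof}

Write $B\approx B'$ if each box lies in $e^{o(n)}$ times the other. Then typically $I(B)=I(B')$. The lemma also applies to boxes that depend on $v$ only through a grid of cubes larger than the boxes, as we see by restricting $\sig$ to the triple of each cube.

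A finite set of triples $(a,b,s)$ is {\em realized at depth $\beta$} if there are a chart, a sequence $n\to\infty$ and times $t\le-\beta n$ such that, for $\sig=\sig_t$, the inequalities $I(Q(a,b))\le s$ hold simultaneously on a set of measure bounded below. Define
\[
e(a,b)=\inf\{s:(a,b,s)\text{ is realized at depth }b\}.
\]
Thus $I(Q(a,b))\ge e(a,b)$ typically, in every chart and at all times $t\le-bn$. The function $e$ is homogeneous of degree $1$. By Lemma \ref{lem:info}(1), it increases in $a$ with slope at most $D_a$, so it is locally Lipschitz. By the same lemma and Theorem \ref{thm:positive},
\[
c_1a\le e(a,b)\le D_aa+D_Rb .
\]
We will show that the upper bound is attained, which proves Theorem \ref{thm:full}.

\para{Pulling back.} Let $\eta>0$ be small and $L=\eta n$. Let $D_{v,r}:V\to V_{g_Lu_ry(v)}$ be the map induced by $g_Lu_r$ on the spaces transverse to $G$-orbits, and let $B_r(a,b)=D_{v,r}^{-1}Q(a,b)$. From now on $r,r_1,r_2,\dots$ are independent and uniform in $[-1/2,1/2]$, and ``typically'' refers to these variables as well.

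\begin{lem}\label{lem:step}
Suppose a finite set of triples $(a,b,s)$ is realized at depth $\beta$. Suppose that each satisfies $C\eta\le b\le\beta$, and either $a=b$ or $a\ge b+C\eta$. Then in some chart, and at some times at most $-(\beta+\eta)n$, the inequalities $I(B_r(a,b))\le s$ hold on a set of $(v,r)$ of measure bounded below. On this set $g_Lu_ry(v)$ lies in a fixed compact set, and in the definition of $B_r(a,b)$ we may replace $v$ by the center of its cube in a grid of side $e^{-C'L}$.
\end{lem}

\begin{proof}
The coordinate $v$ is an affine coordinate for the plane in $T$ spanned by ${\rm Re}\,\om$ and ${\rm Im}\,\om$. A geodesic segment of length $L$ between two charts therefore acts on $v$ by a projective map. This map preserves the fibration over $V^a$. Its first two derivatives, and those of its inverse, are at most $e^{CL}$ on a ball of radius $e^{-CL}$. By the assumptions on $a$ and $b$, the preimage of a translate of $Q(a,b)$ lies in a bounded multiple of its preimage under the derivative. This also justifies moving $v$ within its cube.

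Let $\cK$ be a uniform set of measure close to $1$. Divide the given chart, at the given time $t$, into $e^{2L+o(n)}$ pieces by fixing $r$ and $d$ up to $1/n$, fixing $q$ up to $e^{-2L}/n$, and fixing membership in $g_t\cK$. Let $Y(x)$ be the set of points in the same piece as $x$ whose coordinate $v$ lies in $v(x)+Q(a,b)$. By Lemma \ref{lem:info}(2),
\[
\nu_t(Y(x))\ge e^{-sn-2L-o(n)}
\]
for all the triples, on a set of $x\in g_t\cK$ of measure bounded below. We may assume that $g_{-L}x$ lies in the middle half of one fixed chart. Let $(v,r)$ be its coordinates there. Since $\nu$ is $U$-invariant, the distribution of $(v,r)$ is at most $C\sig_{t-L}\times dr$. The derivative of $g_L$ at $hy(v)$ differs from $D_{v,r}$ by a bounded map, since $hu_{-r}$ is lower triangular.

By (\ref{eq:hh}), the set $g_{-L}Y(x)$ lies in the new chart, and $r$ varies on it by $O(e^{-2L})$. The two charts use different complements to $R$. By Lemma \ref{lem:lift}, the change of complement moves $v$ by a vector in $V^R$ of size at most
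\[
|t|^Ce^{t-L}\le e^{-bn-L+o(n)} ,
\]
and it does not change $h$. Such a vector lies in $e^{o(n)}B_r(a,b)$. This is the reason for the restriction on depth. Hence $g_{-L}Y(x)$ projects into $v+e^{o(n)}B_r(a,b)$. It has $ce^{2L}$ disjoint translates under $U$ in the chart, all with the same projection. So this box has $\sig_{t-L}$-measure at least $e^{-sn-o(n)}$.
\end{proof}

\para{Random flags.} Let $\mathbf H=\SL(2,\R)\times\Sp(H^a)$. Let $\Lambda$ be the diagonal element of its Lie algebra given by the Lyapunov exponents. Its eigenvalues $\chi$ on $V^a$ are the sums of $\pm1$ with exponents of $H^a$. The smallest positive one is $\chi_0=1-\lam$. By Lemma \ref{lem:simple}, the largest one $\chi_1=1+\lam$ is simple. Let $\chi_2\ge\chi_0$ be the second largest. Let $\cF$ be the $\mathbf H$-orbit of the flag whose subspaces $S_\chi$ are the sums of eigenspaces with eigenvalue at most $\chi$.

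For each cube of the grid, use a unitary frame at its center to identify $V^a$ with the standard representation of $\mathbf H$. By regularity, Lemma \ref{lem:growth} applies at typical centers. Applied to the fundamental representations, it shows that typically $D_{v,r}$ acts on $V^a$ as $k'\exp(L\Lambda+o(L))k$, with $k$ unitary and $k'$ bounded. Let $\phi_r\in\cF$ be the image of the standard flag under $k^{-1}$. For $a\ge b+C\eta$, we may then replace $B_r(a,b)$ in Lemma \ref{lem:step} by
\begin{equation}\label{eq:box}
\Big(\sum_\chi e^{-(a+\chi\eta)n}\,{\rm Ball}(S_\chi(\phi_r))\Big)\times\Big(e^{-(b-\eta)n}\,{\rm Ball}(\ell_r\otimes R)+e^{-(b+\eta)n}\,{\rm Ball}(V^R)\Big).
\end{equation}
Here $\ell_r=\R(-r,1)$. The middle subspace of $\phi_r$ is $\ell_r\otimes H^a$. Its hyperplane is $\ell_r\otimes H^a+\R^2\otimes H_r$ for a hyperplane $H_r\subset H^a$.

\begin{lem}\label{lem:generic}
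A nonzero rational function on $\cF^k$ typically has absolute value $e^{o(n)}$ at $(\phi_{r_1},\dots,\phi_{r_k})$.
\end{lem}

\begin{proof}
Such a function is a quotient of two expressions $\langle(k_1\otimes\dots\otimes k_k)\xi,\,e\otimes\dots\otimes e\rangle$ with $\xi\ne0$. Here $e$ spans the top eigenspace of $\Lambda$ in a suitable irreducible representation of $\mathbf H$, and $k_i$ is the unitary factor for $r_i$. This representation has $\lam^-=\lam^+$ by Theorem \ref{thm:hull}(3). So Lemma \ref{lem:growth} gives $|\langle k_i\xi',e\rangle|\ge e^{-o(n)}\|\xi'\|$ typically, for any $\xi'$ independent of $r_i$. Contract the tensor factors one at a time.
\end{proof}

A {\em family} is a product box whose first factor is $\sum_je^{-a_jn}\,{\rm Ball}(S_j)$, where $a_1<a_2<\cdots$ and $S_1\subset S_2\subset\cdots$ are subspaces of $V^a$ that depend rationally and $\mathbf H$-equivariantly on finitely many flags $\phi_{r_i}$. The second factor is defined in the same way from subspaces of $\R^2$, tensored with $R$. We record its scales even if $R=0$. All scales in $V^R$ will be at most the depth at which we are working.

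The sum and the intersection of two families are typically families up to $\approx$. They are obtained by refining the scales and then adding or intersecting the subspaces term by term. For this we need the nonzero principal angles between corresponding subspaces to be at least $e^{-o(n)}$. That follows from Lemma \ref{lem:generic}, since the product of their squared sines is a nonzero rational function.

\begin{lem}\label{lem:polar}
Let $B=B_\emptyset$ be a family. For a word $\omega$ in two letters $\pm$, let $B_{\omega+}$ and $B_{\omega-}$ be the sum and intersection of two independent copies of $B_\omega$. The words of length $k$ are formed from $2^k$ independent copies of $B$.
\begin{enumerate}
\item Typically, the average of $I(B_\omega)$ is at most the average of $I$ over these copies.
\item The proportion of words for which $B_\omega$ is round tends to $1$ as $k\to\infty$.
\item For the family (\ref{eq:box}), the limiting distribution is that of $Q(a+\chi\eta,b+\sgn(\chi)\eta)$, where $\chi$ is a uniformly chosen eigenvalue, counted with multiplicity.
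\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from Lemma \ref{lem:info}(3). Along a random word, the generic dimension of each $S_j$ is a bounded integer-valued martingale. The representations $V^a$ and $\R^2$ are irreducible. So two independent copies of $S_j$ are generically distinct unless $S_j$ is zero or everything, and the martingale moves at every step until it is absorbed. This proves (2). The probability that $S_\chi$ ends as $V^a$ is $\dim S_\chi/D_a$. The first letter determines the scale in $V^R$ and the sign of $\chi$, which proves (3).
\end{proof}

By Jensen's inequality, if an event in $(v,r)$ has measure bounded below, then so does its simultaneous occurrence for any fixed number of independent values of $r$. We use this without further comment.

\begin{lem}\label{lem:concave}
The function $e$ is concave.
\end{lem}

\begin{proof}
For $a>b>0$ and small $\eta$, Lemmas \ref{lem:step} and \ref{lem:polar} give
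\[
e(a,b)\ge\frac1{D_a}\sum_\chi e(a+\chi\eta,\,b+\sgn(\chi)\eta).
\]
If $e$ were not concave, we could subtract a linear function so that $e(1,\cdot)$ is nonnegative on an interval, positive at its ends, and zero somewhere inside. Let $\theta$ be the largest zero. The inequality at $(1,\theta)$ shows that every ratio $(\theta+\sgn(\chi)\eta)/(1+\chi\eta)$ is a zero. These ratios have weighted mean $\theta$, and they differ for $\chi_1$ and $\chi_2$. So one of them exceeds $\theta$, a contradiction.
\end{proof}

\begin{lem}\label{lem:abs}
We have $e(a,b)=D_aa+\beta_0b$ for a constant $\beta_0$.
\end{lem}

\begin{proof}
Let $e$ be differentiable at $(a,b)$, where $a>b>0$. Let $\varphi(a',b')=\alpha D_aa'+\beta_0b'$ be the tangent linear function. By concavity $\varphi\ge e\ge c_1a'$, so $0<\alpha\le1$. By homogeneity it suffices to show that $\alpha=1$ at every such point. Suppose $\alpha<1$. Given $\eps>0$, choose $\eta$ so that $|e-\varphi|<\eps\eta$ within $C\eta$ of $(a,b)$. Implied constants below do not depend on $\eps$ or $\eta$.

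For a family $B$, let $\bar a$ and $\bar b$ be its mean scales, weighted by dimension, and put $X(B)=I(B)-\varphi(\bar a,\bar b)$. Then $X$ satisfies Lemma \ref{lem:info}(3). Round boxes typically have $X\ge-\eps\eta$. Therefore every family typically satisfies
\begin{equation}\label{eq:lower}
X(B)\ge-2\eps\eta ,
\end{equation}
since otherwise Lemma \ref{lem:polar} would produce a round box violating the previous bound with positive probability. Call a box {\em tight} if $X\le O(\eps\eta)$. By (\ref{eq:lower}), sums and intersections of tight families are typically tight.

Apply Lemma \ref{lem:step} to $(a,b,e(a,b)+\eps\eta)$. With positive probability, many copies of $B_r(a,b)$ are tight. By Lemma \ref{lem:polar}(3), a bounded number of sums and intersections shows that $Q(a_1,b_1)$ and $Q(a_2,b_1)$ are simultaneously tight, where $a_i=a+\chi_i\eta$ and $b_1=b+\eta$. This holds at depth $b_1$.

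Now apply Lemma \ref{lem:step} to these two boxes, with $\eta'=(a_1-a_2)/(\chi_0+\chi_2)$ in place of $\eta$. Put
\[
a_3=a_1-\chi_0\eta'=a_2+\chi_2\eta',\qquad a_4=\min(a_1+\chi_0\eta',\,a_2+\chi_1\eta'),\qquad b_3=b_1+\eta' .
\]
Then $a_4-a_3=c\eta$. With positive probability, at depth $b_3$, many copies of $B_r(a_1,b_1)$ and $B_r(a_2,b_1)$ are tight, and hence so are $Q_3=Q(a_3,b_3)$ and $Q_4=Q(a_4,b_3)$. For a subspace $S\subset V^a$, let $Q[S]=Q_4+(Q_3\cap S)$. By the choice of scales,
\begin{align*}
Q_4+(Q_3\cap B_r(a_1,b_1))&\approx Q[\ell_r\otimes H^a],\\
Q_4+(Q_3\cap B_r(a_2,b_1))&\approx Q[\ell_r\otimes H^a+\R^2\otimes H_r].
\end{align*}
Intersect the second box for $r_1$ with the first for $r_2$, and then add the first for $r_3$. We find that
\[
B_*=Q[\ell_{r_3}\otimes H^a+\R^2\otimes H_{r_1}]
\]
is tight. With $I_0=\varphi(a_3,b_3)$, this says
\begin{equation}\label{eq:tight}
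I(B_*)\le I_0+\alpha(a_4-a_3)+O(\eps\eta).
\end{equation}

The quotient $V^a/(\R^2\otimes H_{r_1})$ is a plane, and $B_*$ projects to a thin rectangle in this plane whose direction $\ell_{r_3}$ is independent of $r_1$. We apply Kaufman's proof of Marstrand's projection theorem. For $a_3\le u\le a_4$, let $B^u=Q(u,b_3)+(Q_3\cap(\R^2\otimes H_{r_1}))$. This is a family, so (\ref{eq:lower}) gives $I(B^u)\ge I_0+2\alpha(u-a_3)-2\eps\eta$. A point of $Q_3\sm CB^u$ lies in $B_*$ for a set of $r_3$ of measure $O(e^{-(a_4-u)n})$. Sum over a grid of values of $u$ with mesh $\eps\eta$, and apply Markov's inequality in $r_3$. Typically,
\begin{align*}
I(B_*)&\ge I_0+\min_u\big(2\alpha(u-a_3)+a_4-u\big)-O(\eps\eta)\\
&=I_0+\min(1,2\alpha)(a_4-a_3)-O(\eps\eta).
\end{align*}
For small $\eps$ this contradicts (\ref{eq:tight}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:full}]
Let $j_0=\beta_0-D_R\le0$, so that typically $J(Q(a,b))\ge j_0b$. We must show $j_0=0$. Fix a small $\eta$, and let $\eps>0$. Lemma \ref{lem:step} with $a=b=1$ gives boxes $B_r=B_r(1,1)$ with $J(B_r)\le j_0+\eps$ with positive probability. Here we use that $D_{v,r}$ preserves volume up to a constant.

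Let $B_r'$ be the sum of $B_r\cap V^R$ and the ball of radius $e^{-n-2L}$. Then $B_r'\subset CB_r$, so $J(B'_r)\le j_0+\eps$. Two independent copies of $B'_r$ have sum $\approx Q'=Q(1+2\eta,1-\eta)$ and intersection $\approx Q(1+2\eta,1+\eta)$. By Lemma \ref{lem:info}(3),
\[
J(B_r')\ge j_0-\eps,\qquad J(Q')\le j_0(1-\eta)+2\eps .
\]
For any box $B\supset Q'$, it follows that
\begin{equation}\label{eq:add}
J(B+B_r)\le J(B)+J(B_r)-J(B\cap B_r)\le J(B)+2\eps .
\end{equation}

By Theorem \ref{thm:hull}(3), every nonzero invariant subbundle of the dual bundle $V^*$ contains $(V^a)^*$. So $V^*$ has $\lam^-=\lam^+=\chi_1$. By Lemma \ref{lem:growth}, the box $B_r$ typically has diameter $e^{-n+\chi_1L+o(n)}$, and has the same width in any direction chosen in advance. Let $k=\dim V$. Choose vectors of this length in $B_{r_1},\dots,B_{r_k}$ in turn, each time using a direction orthogonal to the previous vectors. This shows that $B_{r_1}+\dots+B_{r_k}$ contains a ball of radius $e^{-n+\chi_1L-o(n)}$. By (\ref{eq:add}) and Lemma \ref{lem:info}(1),
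\[
j_0(1-\chi_1\eta)\le J(Q(1+2\eta,1-\chi_1\eta))\le j_0(1-\eta)+(2k+2)\eps .
\]
Since $\chi_1>1$ and $\eps$ is arbitrary, $j_0=0$.
\end{proof}

\section{Real Rel invariance}\label{sec:rel}

In this section the rank of $\cN$ is arbitrary.

\begin{thm}\label{thm:relinv}
Every regular measure $\nu$ is invariant under $R$.
\end{thm}

Let $Z$ be the identity component of the stabilizer of $\nu$ in $R$, let $k=\dim Z$, and suppose $Z\ne R$. Superscripts $Z$ and $\perp$ denote components in $Z$ and in its orthogonal complement in $R$. Replacing $\nu$ by some $\nu_{-t}$, we may assume that a chart has positive measure. Let $\cK$ be a uniform set of measure greater than $0.99$ consisting of points whose horocycles equidistribute. Let $Y\subset\cK$ be a subset of the chart of positive measure such that every horocycle arc starting in $Y$, of length at least $S_0$, spends at least $0.98$ of its time in $\cK$.

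For a point of the chart, let $\zeta\in R$ be the component of $v_2+qv_1$ in $R$. If $x=y+w$ and $x'=y'+w'$ lie in the chart, then
\begin{equation}\label{eq:relative}
y'=h'h^{-1}(y+\bar v),\qquad \bar v\in V^R+O(|\Delta v^a|),\qquad \bar v_2=c\,\Delta\zeta+O(|\Delta q|+|\Delta v^a|),
\end{equation}
where $c$ is a scalar close to $1$. Fix a large constant $C_1$. A {\em $t$-cell} is a piece of the partition of $Y$ obtained by fixing $q$, $\zeta^Z$ and $v^a$ up to $e^{-2t}$, $e^{-t}$ and $e^{-C_1t}$, respectively. A {\em fine $t$-cell} is obtained by also fixing $d$ and $w$ up to $t^{-C_1}$. A cell is {\em thin} if $\zeta^\perp$ varies on it by at most $e^{-t}$. There are $O(e^{(2+k+C_1D_a)t})$ cells, and at most $t^C$ times as many fine cells.

\begin{lem}\label{lem:shear}
If $Y$ has small enough diameter, then every fine $t$-cell is thin for large $t$.
\end{lem}

\begin{proof}
Otherwise there are pairs $x,x'$ at distance tending to $0$, in a common fine $t$-cell with $t\to\infty$, such that $|\Delta\zeta^\perp|>e^{-t}$. By (\ref{eq:relative}), $e^{-t}/2\le|\bar v_2|\le3|\bar v_2^\perp|$. Fix a small $\delta>0$, and put $S=\delta/|\bar v_2|$. Then $S\to\infty$ and $S\le e^t$.

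For $0\le s\le S$, choose $s'$ so that $h_s=u_{s'}h'h^{-1}u_{-s}$ is lower triangular. By (\ref{eq:hh}), $h_s=1+O(t^{-C_1})$ and $ds'/ds\to1$. So there is $s\in[S/2,S]$ with $u_sx\in\cK$ and $u_{s'}x'\in\cK$. In period coordinates,
\begin{equation}\label{eq:shear}
u_{s'}x'=h_s\big(u_sx+u_s\bar v+h_s^{-1}w'-w\big).
\end{equation}
The backward geodesics of $x$ and $u_sx$ are a bounded distance apart at time $\frac12\log S$. By Lemma \ref{lem:lift}, parallel transport on $\wt F$ from $x$ to $u_sx$ has norm at most $t^C$. For large $C_1$, the displacement in (\ref{eq:shear}) is therefore $(s\bar v_2,0)+o(1)$. It is small both at $u_sx$ and after flowing backward for time $\frac12\log S$, where the identity is local. So (\ref{eq:shear}) holds in $\cH$.

In the limit we obtain points $x_\infty$ and $\Rel_zx_\infty$ of $\cK$, where $z\in R$, $|z|\le\delta$ and $|z^\perp|\ge\delta/6$. The map $\Rel_z$ commutes with $U$ and is continuous almost everywhere, and both horocycles equidistribute. So $z$ stabilizes $\nu$. For small $\delta$ this contradicts the definition of $Z$.
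\end{proof}

We shrink $Y$ accordingly. Next we describe cells at time $-t$. Fix a second chart. Suppose that $x,x'\in Y$ are within $\rho$ of each other, that $|\Delta q|\le\rho e^{-2t}$, $|\Delta\zeta|\le\rho e^{-t}$ and $|\Delta v^a|\le e^{-C_1t}$, and that $g_{-t}x$ lies in the second chart. If $\rho$ is small, then by (\ref{eq:hh}) and (\ref{eq:relative}), $g_{-t}x'$ is close to $g_{-t}x$. As in Lemma \ref{lem:step}, the change of complement contributes a real Rel displacement $O(t^Ce^{-t})$. Write $z=(z_1,z_2)$ for the coordinate $v^R$ in the second chart. Then in that chart
\begin{equation}\label{eq:slab}
\Delta r=O(e^{-2t}),\qquad \Delta z_1+r\Delta z_2=O(t^Ce^{-t}),\qquad |\Delta z^\perp|\ge ce^t|\Delta\zeta^\perp|-O(t^Ce^{-t}).
\end{equation}
A thin cell can be cut into boundedly many pieces on which these hypotheses hold. We do so without changing terminology.

A {\em plaque} is a local orbit of $U\times Z$ in a chart. The conditional measures of $\nu_{-t}$ on plaques are Haar measures, and $z^\perp$ is constant on plaques. If $\cC$ is a thin $t$-cell, two points of $g_{-t}\cC$ on one plaque come from points on one plaque of the first chart. Hence
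\begin{equation}\label{eq:plaque}
g_{-t}\cC\text{ meets each plaque in Haar measure }O(e^{-(2+k)t}).
\end{equation}

\begin{lem}\label{lem:rankone}
If $\cN$ has rank $1$, then after passing to a subset of $Y$ of positive measure, every $t$-cell is thin.
\end{lem}

\begin{proof}
Cover $K_0\cap\cN$ by the middle halves of finitely many charts. Fix one of them and a large integer $t$. Call a plaque {\em heavy} if it meets $g_{-t}Y$ in Haar measure at least $t^{-2}$.

Consider $l\le e^{t/4}$ heavy plaques whose coordinates $z^\perp$ are $e^{-t/2}$-separated. By (\ref{eq:slab}), the fine cells whose images meet two given plaques have $r$ in an interval of length $t^Ce^{-t/2}$. Discarding these cells removes less than half of the intersection of each plaque with $g_{-t}Y$. By (\ref{eq:plaque}), each plaque then meets at least $ct^{-2}e^{(2+k)t}$ fine cells that meet none of the others. So $l\le t^C$. Thus the coordinates $z^\perp$ of all heavy plaques lie within $e^{-t/2}$ of a set $\Sigma$ with at most $t^C$ elements.

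Call $x\in Y$ {\em $t$-bad} if $g_{-t}x$ lies in the chart and one of the following holds:
\begin{itemize}
\item its plaque is not heavy;
\item its coordinate $r$ satisfies $|\xi_1+r\xi_2|\le Ce^{-t/2}$ for some $\xi\in\Sigma-\Sigma$ with $|\xi|\ge e^{-t/4}$.
\end{itemize}
These points have measure $O(t^{-2})$. By the Borel--Cantelli lemma, there is $Y'\subset Y$ of positive measure with no $t$-bad points for large $t$, in any of the charts. We may take the diameter of $Y'$ as small as we wish.

Suppose that $x,x'\in Y'$ lie in a cell and violate thinness. Write $|\Delta\zeta^\perp|=e^{-s}$. Then $s$ is large, $|\Delta q|\le e^{-2s}$ and $|\Delta\zeta|\le2e^{-s}$. Choose an integer $t\in[0.9s,0.95s]$ with $g_{-t}x\in K_0$. Both $g_{-t}x$ and $g_{-t}x'$ lie on heavy plaques of one chart. By (\ref{eq:slab}), $|\Delta z^\perp|\ge ce^{-t/9}$ and $\Delta z_1+r\Delta z_2=O(t^Ce^{-t})$. So $x$ is $t$-bad, a contradiction.
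\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:relinv}]
It suffices to show that the part of $g_{-t}Y$ in any given chart has measure tending to $0$ along one sequence of times, since then $\nu(Y)=0$. Let $\cC$ be a thin $t$-cell, and let $\cC^*\subset V$ be the projection of the part of $g_{-t}\cC$ in the chart. By (\ref{eq:plaque}), this part has measure $O(e^{-(2+k)t}\sig_{-t}(\cC^*))$.

Suppose the rank is $1$. By Lemma \ref{lem:rankone}, $Y$ is covered by $O(e^{(2+k)t})$ thin cells. By (\ref{eq:slab}), each $\cC^*$ lies within $o(1)$ of a proper affine subspace of $V$. Along the sequence from Lemma \ref{lem:seq}, $\sig_{-t}(\cC^*)\to0$ uniformly in $\cC$, as required.

Suppose the rank is at least $2$, and use fine cells. The projection of $\cC^*$ to $V^a$ lies in a box of volume $O(e^{-C_1D_at})$ with sides at least $e^{-(C_1+2)t}$. By (\ref{eq:slab}), its projection to $V^R$ lies in a box of volume $t^Ce^{-t\dim R}$ with sides at least $e^{-t}$. We apply Theorem \ref{thm:full} with $n=t$. After discarding a set of measure $o(1)$,
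\[
\sig_{-t}(\cC^*)\le e^{-(C_1D_a+\dim R)t+o(t)} .
\]
Since $r$ varies by $O(e^{-2t})$ on $g_{-t}\cC$, the cell contributes at most $Ce^{-2t}$ times this amount. Summing over the fine cells gives $e^{(k-\dim R)t+o(t)}$, which tends to $0$.
\end{proof}

In the rank $1$ case of this proof, $\cC^*$ is understood to be saturated along plaques. This is harmless: the condition on $z_1^\perp+rz_2^\perp$ in (\ref{eq:slab}) still confines it near a proper affine subspace, because $Z\ne R$.

\section{The classification}\label{sec:proof}

\begin{thm}\label{thm:unique}
The only regular measure supported on $\cN$ is $m_\cN$.
\end{thm}

\begin{proof}
Let $\nu$ be such a measure, $\varphi\in C_c^\infty(\cH)$ and $\eps>0$. Fix finitely many charts that carry all but $\eps$ of $\nu_{-t}$ for large $t$. Let $\varphi_t(y)$ be the average of $\varphi(g_tu_r\Rel_zy)$ over $(r,z)$ in a small fixed box in $\R\times R$. By Theorem \ref{thm:relinv}, $\nu(\varphi)=\nu_{-t}(\varphi_t)$. By (\ref{eq:gap}), the set where $|\varphi_t-m_\cN(\varphi)|>\eps$ has $m_\cN$-measure at most $Ce^{-ct}$.

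There is $\rho>0$ such that, for large $t$, we have $|\varphi_t(y')-\varphi_t(y)|\le\eps$ whenever the coordinates $h$ and $v^R$ differ by at most $\rho$ and the coordinates $v^a$ differ by at most $e^{-3t}$. Indeed, after a change of variables $(r,z)\mapsto(r',z')$ that is $C^1$-close to the identity, $u_{r'}\Rel_{z'}y'$ differs from $u_r\Rel_zy$ by a small lower triangular matrix, a small vertical vector, and a vector of size $O(e^{-3t})$. All three stay small under $g_t$.

It follows that the set where $|\varphi_t-m_\cN(\varphi)|>2\eps$ lies over $O(e^{(3D_a-c)t})$ cubes of side $e^{-3t}$ in $V^a$. In rank $1$ it is therefore empty for large $t$. In higher rank its $\nu_{-t}$-measure tends to $0$ by Theorem \ref{thm:full}. Hence $\nu(\varphi)=m_\cN(\varphi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mu$ be ergodic and saddle connection free, and take $\cN$, $\nu$ and $w'$ from Theorem \ref{thm:limit}. By Theorem \ref{thm:relinv} and Lemma \ref{lem:mass}, $\nu$ corresponds to a probability measure $\eta$ on $\cX$ that is ergodic for $U\times R$. Consider the projection of $\eta$ to $\cN$. The backward geodesic of a typical point converges exponentially fast to that of a $\nu$-typical point. By the dichotomy in the proof of Theorem \ref{thm:limit}, almost every $U$-ergodic component of the projection is regular. So the projection is $m_\cN$ by Theorem \ref{thm:unique}. By Lemma \ref{lem:flat} and ergodicity, $\eta=\eta_w$ for a bounded $w$. Thus $\nu=m_{\cN,w}$.

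It remains to show that $w'=0$. If not, then ${\rm Sym}^2E$ has a nonzero semidefinite $U$-invariant section over $(\cY,\nu)$. These sections form a finite-dimensional cone on which $R$ acts. So there is one that each $\Rel_z$ multiplies by $e^{\chi(z)}$, for some linear $\chi$. As in the proof of Lemma \ref{lem:mass}, parallel transport on $H^1$ along $\Rel_z$ has norm at most $|z|^C$ at most points when $|z|$ is large. So $\chi=0$. The section is then $R$-invariant, and it passes through $\cZ$ to a $U$-invariant section over $(\cX,\eta)$. The Gaussian measures with these covariances give a $U$-invariant probability measure on $E$ that projects to $m_\cN$ and is not supported on the zero section. This contradicts Lemma \ref{lem:noE}. Hence $\mu=m_{\cN,w}$.

Conversely, the ergodic components of a translate $m_{\cN,w}$ are translates. The uniqueness in Theorem \ref{thm:limit} shows that they have the same manifold $\cN$ and the same orbit closure of normal vectors. So $m_{\cN,w}$ is ergodic.
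\end{proof}

Suppose that $m_{\cN,w}$ is supported on an affine invariant manifold $\cM$. Then so is $m_{\cN,e^{-t}w}$ for all $t$. Hence $\cN\subset\cM$, and by looking near a typical point of $\cN$ we see that $w$ is tangent to a sheet of $\cM$ that contains the sheet of $\cN$.

\begin{proof}[Proof of Corollary \ref{cor:rel}]
If $\cM$ has rank $1$, then the tangent spaces of $\cM$ and $\cN$ have the same image under $p$. So $w$ is represented by an element of $\ker p$. In genus $2$ the second Lyapunov exponent is always positive \cite{Bai}, so $F=0$ and the same conclusion holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equi}]
There are countably many orbit closures, so $\cM$ is well defined by ergodicity. For every special $\cN'\subset\cM$, the function $f_{\cN'}$ is finite $\tau$-almost everywhere. Let $\nu$ be a limit of $g_t\tau$ as $t\to\infty$. Theorem \ref{thm:f}, applied to truncations of $f_{\cN'}$, shows that $\nu$ is a probability measure and that $\sup_t\int f_{\cN'}\,d\nu_t<\infty$. In particular, $\nu$ is saddle connection free. Its ergodic components are translates $m_{\cN,w}$ supported on $\cM$. Since $g_{-t}m_{\cN,w}\to m_\cN$, the bound forces $\cN=\cM$ for almost every component. Then $w=0$, so $\nu=m_\cM$.

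For the second statement, take $\tau=\Rel_zm_\cN$, so that $g_t\tau=\Rel_{e^tz}m_\cN$. The limit is unchanged when $s$ is shifted, so $\cM$ is invariant under $\Rel_{\R z}$. It contains $\cN$, as we see by letting $t\to-\infty$. Any affine invariant manifold with these two properties supports $\tau$, and so contains $\cM$.
\end{proof}

The first paragraph of this proof applies without change when $\tau$ is the length measure on a horocycle arc. So the exceptional set of times in the result of \cite{For21} that is used in \cite{Win} can be taken to be empty.

\end{document}
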